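\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\title{Point objects and stability conditions on local Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\operatorname{D}}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
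\newcommand{\cT}{\mathcal T}
\newcommand{\m}{\mathfrak m}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{abstract}
We consider the whole space of stability conditions on a projective crepant resolution of a Gorenstein threefold singularity. We show that a general stability condition, in any connected component, becomes geometric after a derived equivalence with another crepant resolution, and that the autoequivalence group permutes the components transitively. In particular, every stability condition on the canonical bundle of a del Pezzo surface deforms to one whose heart is the category of nilpotent modules over a rolled-up helix algebra.
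\end{abstract}

\maketitle

\section{Introduction}

A tilt replaces the heart of a t-structure by a neighbouring one, and the space of stability conditions \cite{B1} organises such moves into a complex manifold. For the canonical bundle of a del Pezzo surface, Bridgeland and Stern \cite{BS} proved that the algebras defined by geometric helices are closed under tilting. Bousseau \cite{Bou} and Nordskova and Van den Bergh \cite{NV} have since shown that tilts and a few elementary operations connect all geometric helices. These results explore the stability space outwards from a known point. They do not say whether it has other parts, unrelated to helices or indeed to geometry.

Our aim is to show that, up to derived equivalence, it has none. The proof makes no use of exceptional collections, and applies to all projective crepant resolutions of threefolds. We begin by recalling the geometric chamber, then state the results (Theorems \ref{geom} and \ref{main}) and apply them to helices.

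\subsection*{Notation}
We work over $\C$. The bounded derived category of coherent sheaves on $Y$ is denoted $\D(Y)$. Functors between derived categories are derived. A stability condition is written $\sigma=(Z,\cP)$, and $m(E)$ is the mass of an object $E$, the sum of the numbers $|Z(E_i)|$ over its Harder-Narasimhan factors.

\subsection{The geometric chamber}

Let $X$ be a normal affine Gorenstein threefold with a closed point $o$, and let $f\colon Y\to X$ be a projective crepant resolution. The singularities of $X$ need not be isolated, and the fibre $F=f^{-1}(o)$ may contain surfaces. We treat $X$ as a germ, and freely replace it by an \'etale neighbourhood of $o$.

Let $\D\subset\D(Y)$ be the subcategory of objects supported on $F$. We write $\Stab(\D)$ for the space of numerical stability conditions on $\D$ with the support property (see Section \ref{ass}), and $\delta$ for the numerical class of a skyscraper sheaf.

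\begin{defn}
The \emph{geometric chamber} $U(Y)\subset\Stab(\D)$ consists of the stability conditions for which the sheaves $\OO_y$, $y\in F$, are all stable of the same phase.
\end{defn}

If $Y'\to X$ is another crepant resolution, an \emph{equivalence over $X$} is a Fourier-Mukai equivalence $\Phi\colon\D(Y')\to\D(Y)$ whose kernel is supported on $Y'\times_XY$. It gives a subset $\Phi(U(Y'))\subset\Stab(\D)$. We write $\Aut(\D)$ for the group of autoequivalences of $\D$ induced by equivalences over $X$.

\subsection{Main results}

The first theorem says that these subsets account for the whole space.

\begin{thm}\label{geom}
Every $\sigma\in\Stab(\D)$ has a semistable object of class $\delta$; in particular $Z(\delta)\neq0$. If $\sigma$ lies outside a locally finite union of real hypersurfaces, then there is a projective crepant resolution $Y'\to X$ and an equivalence $\Phi\colon \D(Y')\to\D(Y)$ over $X$ such that $\sigma\in\Phi(U(Y'))$. Consequently
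\[\Stab(\D)=\bigcup_{(Y',\Phi)}\overline{\Phi(U(Y'))}.\]
\end{thm}

The second says that there is only one component up to symmetry.

\begin{thm}\label{main}
The chamber $U(Y)$ is non-empty, open and connected. Let $\Stab^\dagger(\D)$ be the connected component containing it. Then
\[\Stab(\D)=\bigcup_{\Phi\in\Aut(\D)}\Phi(\Stab^\dagger(\D)).\]
Moreover every projective crepant resolution $Y'\to X$ has an equivalence $\Psi$ over $X$ with $\Psi(U(Y'))\subset\Stab^\dagger(\D)$.
\end{thm}

\begin{remark}
We do not prove that $\Stab(\D)$ itself is connected. By Theorem \ref{main} this is equivalent to the statement that $\Aut(\D)$ preserves $\Stab^\dagger(\D)$, which we have not been able to establish. For smooth projective varieties the analogous statement can fail \cite{No}.
\end{remark}

\subsection{Rolled-up helix algebras}

Let $S$ be a del Pezzo surface and $Y$ the total space of $\omega_S$, so that $X$ is the anticanonical cone. A geometric helix $\mathbb H$ on $S$ defines a Calabi-Yau algebra $B(\mathbb H)$ derived equivalent to $Y$ \cite[Theorem 1.6]{BS}. This algebra is a noncommutative crepant resolution of $X$ in the sense of \cite{V2}. Other examples of such resolutions are the skew group algebras of finite subgroups of $\operatorname{SL}_3(\C)$, and the algebras of consistent dimer models.

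\begin{cor}\label{helix}
Let $B$ be a noncommutative crepant resolution of $X$. Every connected component of $\Stab(\D)$ contains a stability condition whose heart is the image, under an equivalence $\D(B)\to\D(Y)$, of the category of finite-dimensional $B$-modules supported at $o$.

In particular, for any geometric helix $\mathbb H$ on a del Pezzo surface $S$, every stability condition on $\omega_S$ can be deformed to one whose heart is equivalent to the category of nilpotent $B(\mathbb H)$-modules.
\end{cor}

\subsection{Earlier work}

A chamber structure indexed by pairs $(Y',\Phi)$ was proposed by Toda \cite{To}, who established it on one component when $f$ is small; see also Hirano and Wemyss \cite{HW}. For $\omega_{\PP^2}$, Bridgeland \cite{B3} described the region given by helices, and Bayer and Macr\`i \cite{BM} proved that the translates of $\overline{U(Y)}$ cover one component. Bayer, Craw and Zhang \cite{BCZ} constructed nef divisors on moduli spaces of complexes with compact support, with this picture as one motivation. Hara and Hirano \cite{HH} study regions of the stability space defined by modification algebras of isolated singularities. We know of no earlier result that controls all components when $F$ contains a surface.

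The closest analogue of Theorem \ref{main} is Ouchi's recent theorem \cite{Ou} that autoequivalences act transitively on the components of the stability space of a K3 surface. He too constructs a moduli space of point-like objects. His proofs that it is non-empty and bounded rest on the relation $\dim\Ext^1(E,E)=v(E)^2+2$ for stable objects, which has no counterpart in dimension three.

We use instead the points of $Y$ which lie \emph{outside} $F$. As such a point moves into $F$ along an arc, its structure sheaf has a semistable limit (Section \ref{limits}). These limits form a smooth space by the argument of Bridgeland, King and Reid \cite{BKR}, and a bounded one by a compactness property of arc spaces (Section \ref{moduli}). Sections \ref{chamber} and \ref{flops} show that geometric chambers are connected, and that those of neighbouring resolutions are adjacent.

\subsection{An example}

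Take $S$ to be the blow-up of $\PP^2$ at one point. The cone $X$ has two projective crepant resolutions: $Y=\omega_S$, and its flop $Y^+$, whose fibre is the union of a plane and a rational curve. By Theorem \ref{geom}, a general stability condition makes either the points of $Y$ or the points of $Y^+$ stable, after a derived equivalence. By Theorem \ref{main} and Corollary \ref{helix}, each component contains chambers of both kinds, as well as a region belonging to the helix generated by $(\OO,\OO(h-e),\OO(h),\OO(2h-e))$, where $h$ is the class of a line and $e$ the exceptional curve.

\section{Stability conditions}

This section fixes the setting and lists the standard facts we need.

\subsection{Assumptions}\label{ass}

We assume $\omega_X$ is trivial. Let $\m$ be the ideal of $o$, and $X^\circ$ the smooth locus of $X$. Since $f$ is crepant it is an isomorphism over $X^\circ$. Serre duality gives $\Hom(V,E)\cong\Hom(E,V[3])^*$ for $V\in\D(Y)$ and $E\in\D$.

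Let $N$ be the quotient of $K_0(\D)$ by the classes $v$ with $\chi(V,v)=0$ for all $V\in\D(Y)$. By Riemann-Roch its rank is at most $\dim H_*(F,\Q)$. We take $X$ small enough that this rank is maximal. Then $N$ is a lattice, and neither $\D$ nor $N$ changes when $X$ is shrunk further. Equivalences over $X$ preserve both. The class $\delta$ is primitive, since $\chi(\OO_Y,\delta)=1$. For $Y=\omega_S$ one has $N=K_0(S)$.

All central charges factor through $N$. The \emph{support property} asks for a constant $C$ with $\|E\|\le C|Z(E)|$ for all semistable $E$, where $\|\cdot\|$ is a fixed Euclidean norm on $N_\R$. We shall also use the space $\Stab_\Gamma(\D)$ defined in the same way by a quotient lattice $\Gamma$ of $N$.

\subsection{Standard facts}

\begin{itemize}
\item[(S1)] The map $\sigma\mapsto Z$ is a local homeomorphism. A lift of a path $(Z_s)_{s\le s_*}$ which is defined for $s<s_*$ extends to $s_*$ if the support constants stay bounded \cite{B1}, \cite[Appendix A]{BMS}.
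\item[(S2)] Semistable objects of bounded mass have finitely many classes. Given $\sigma$ and a bound on the mass of $E\in\cP(\phi)$, there is a neighbourhood of $\sigma$ in which the stability of $E$ is tested by its subobjects in $\cP(\phi)$. Outside a locally finite union of real hypersurfaces, semistable objects of a fixed primitive class are stable, and the set of them is locally constant \cite[Section 9]{B2}.
\item[(S3)] A triangle $E\to E'\to E''$ gives $m(E')\le m(E)+m(E'')$ \cite[Proposition 3.3]{Ik}. The mass functions of two stability conditions in the same component have bounded ratio \cite[Section 8]{B1}.
\item[(S4)] If $\Im Z$ has discrete image then $\cP(0,1]$ is noetherian \cite[Proposition 5.0.1]{AP}.
\end{itemize}

We also need the intersection theorem in the following form \cite{BI}, \cite[Section 5]{BKR}.

\begin{thm}\label{inter}
Let $A$ be a local $\C$-algebra essentially of finite type, and let $0\to P_s\to\cdots\to P_0\to0$ be a non-exact complex of finite free modules with homology of finite length. Then $s\ge\dim A$. If $s=\dim A$ and $H_0$ is the residue field, then $A$ is regular and the other homology groups vanish.
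\end{thm}

\section{Semistable limits}\label{limits}

In this section $\sigma\in\Stab(\D)$ is arbitrary. We adapt Langton's method of semistable reduction \cite{La}; see \cite{AP} for a version for complexes. Since $\sigma$ gives no notion of stability on the generic fibre, we control the process by mass.

\subsection{Families}

Put $R=\C[[t]]$ and $K=\C((t))$. A \emph{family} is an object $\cE\in\D(Y_R)$, with support proper over $R$, whose special fibre $\cE_0$ lies in $\D$. For two families, $\RHom(\cE,\cE')$ is a perfect complex of $R$-modules, compatible with passage to the two fibres.

\begin{lemma}\label{langton}
The generic fibre $\cE_K$ of a family is an iterated extension of the generic fibres of families $\cQ^i$ such that each $\cQ^i_0$ is semistable and $\sum_i m(\cQ^i_0)\le m(\cE_0)$.
\end{lemma}

\begin{proof}
By (S2) there are finitely many masses below any bound, so we can use induction on $m(\cE_0)$. Suppose $\cE_0$ is non-zero and unstable, and let $G\to\cE_0\to Q$ be the triangle defining its Harder-Narasimhan factor $Q$ of lowest phase. Let $\cE'$ be the fibre of the map from $\cE$ to the push-forward of $Q$. Then $\cE'_K=\cE_K$, and there is a triangle
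\[Q\longrightarrow\cE'_0\longrightarrow G\]
such that $\cE'_0\to\cE_0$ factors through $G$. By (S3), $m(\cE'_0)\le m(\cE_0)$.

Repeating, we get a sequence $\cdots\to\cE^{(1)}\to\cE^{(0)}=\cE$ with triangles $G_n\to\cE^{(n)}_0\to Q_n$. We may assume that the mass never drops and that no $\cE_0^{(n)}$ is semistable. The phases of the $Q_n$ are non-decreasing and bounded above by the top phase of $\cE_0$. By (S2) they are eventually constant.

When $Q_n$ and $Q_{n+1}$ have the same phase $\phi$, the composite $Q_n\to\cE_0^{(n+1)}\to Q_{n+1}$ is surjective in $\cP(\phi)$, because $G_n$ has no maps to its cokernel. So it is eventually an isomorphism. Discarding finitely many terms, we can assume that all the composites $G_{n+1}\to\cE^{(n+1)}_0\to G_n$ are isomorphisms.

Choose a smooth projective compactification $\bar Y$ of $Y$, and let $\cG$ be the homotopy limit of the $\cE^{(n)}$ in the quasi-coherent derived category of $\bar Y_R$. The system $(\cE_0^{(n)})$ is pro-isomorphic to the constant system $G_0$, so $\cG_0=G_0$. For any $V\in\D(\bar Y)$ the complex $\RHom(V_R,\cG)$ is derived $t$-complete, with finite-dimensional reduction modulo $t$. It is therefore perfect over $R$. As $\bar Y$ is smooth and projective this implies that $\cG$ is perfect, so it is a family. The cone on $\cG\to\cE$ is a family with special fibre $Q_0$. Since $m(G_0)+m(Q_0)=m(\cE_0)$, the induction hypothesis applied to $\cG$ completes the proof.
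\end{proof}

\subsection{Limits of arcs}

An \emph{arc} will mean a morphism $\gamma\colon\Spec R\to X$ taking the closed point to $o$ and the generic point into $X^\circ$. It defines a $K$-point $y_\gamma$ of $Y_K$. A \emph{limit} of $\gamma$ is the special fibre of a family with generic fibre $\OO_{y_\gamma}$. All limits have class $\delta$, because $\chi(V,-)$ is constant in families.

\begin{prop}\label{limit}
Every arc has a semistable limit. Any two stable limits of the same arc are isomorphic.
\end{prop}

\begin{proof}
Call a family \emph{relevant} if the support of its generic fibre contains $y_\gamma$. The graph of the lift of $\gamma$ to $Y$ gives one. Let $\mu$ be the least mass of the special fibre of a relevant family. By Lemma \ref{langton} it is attained by a family $\cQ$ with $\cQ_0$ semistable.

Since $X$ is affine and $f$ is an isomorphism near $y_\gamma$, this point is isolated in any proper subscheme of $Y_K$ containing it. Thus $\cQ_K=A\oplus A'$, with $A\neq0$ supported at $y_\gamma$ and $A'$ supported away from it. By semicontinuity $A$ has no self-extensions of negative degree. Hence it is a shift of a sheaf, for otherwise its top cohomology sheaf would map onto a point in the socle of its bottom one. The same applies to any relevant family with semistable special fibre.

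Suppose $\cQ_K$ is not a shift of $\OO_{y_\gamma}$. Then it has a non-zero endomorphism $g$ which is not invertible on $A$. Rescaling by a power of $t$, we can assume that $g\in\End(\cQ)$ and $g_0\neq0$. Let $\cE$ be the cone on $g$. Taking kernel and cokernel among semistable objects of the phase of $\cQ_0$, we find
\[m(\cE_0)=|Z(\ker g_0)|+|Z(\operatorname{coker}g_0)|<2\mu.\]
But $\cE_K$ has cohomology at $y_\gamma$ in two different degrees. So when Lemma \ref{langton} is applied to $\cE$, at least two of the families $\cQ^i$ are relevant. This contradicts the definition of $\mu$, and proves the first claim.

By semicontinuity, two limits of the same arc have non-zero maps in both directions. This gives the second claim.
\end{proof}

\section{The geometric chamber}\label{chamber}

Here we prove that $U(Y)$ is non-empty and connected. The outline is that used for smooth surfaces \cite{B2,BMS,De}, but $F$ may be reducible and non-reduced, so we need a substitute for the Bogomolov inequality. We also treat a noncommutative variant, which is required in Section \ref{flops}.

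\subsection{Two models}\label{models}

We consider a variety $W$ projective over $X$, with a relatively very ample line bundle $\OO(1)$, a sheaf of algebras $\A$ and a lattice $\Gamma$. These are of one of two kinds.
\begin{itemize}
\item[(I)] $W=Y$, $\A=\OO_Y$ and $\Gamma=N$.
\item[(II)] $g\colon Y\to W$ is a flopping contraction over $X$, and $\A=g_*\cE nd(V)$ for Van den Bergh's relative tilting bundle $V$. The lattice $\Gamma$ is the quotient of $N$ which records the Hilbert polynomial of an $\A$-module.
\end{itemize}
In case (II) we use the following results of \cite[Sections 3 and 4]{V1}. The sheaf $\A$ is Cohen-Macaulay. If $Y^+\to W$ is the flop, there are equivalences $\D(Y)\cong\D(\A)\cong\D(Y^+)$ over $W$, the first being $g_*(V^\vee\otimes-)$. They identify coherent $\A$-modules with categories of perverse sheaves on $Y$ and on $Y^+$. Each of these is a tilt of the category of coherent sheaves, lies in degrees $-1$ and $0$, and contains all zero-dimensional sheaves.

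A \emph{module} will mean a coherent $\A$-module supported on the fibre $F_W$ of $W$ over $o$. Its dimension and Euler characteristic $\chi$ are those of the underlying sheaf. The simple modules are zero-dimensional, and we call them \emph{points}. Put
\[d(E)=\chi(E(1))-\chi(E),\qquad r(E)=d(E(1))-d(E).\]
Thus $r$ is positive on modules of dimension two and zero on the others. Write $\bar v$ for the image of $v$ in $\Gamma_\R/\R\delta$. A central charge is \emph{normalised} if
\[Z=-\chi+\xi+i\theta\quad\text{with }\xi,\theta\in\delta^\perp\subset\Gamma_\R^*.\]
We call $\theta$ \emph{ample} if there is an $\epsilon>0$ with $\theta(T)\ge\epsilon\|\bar T\|$ for all modules $T$ of dimension at most one. The ample functionals form a convex open set containing $d$. In case (II) each $\theta$ is a combination of $d$ and $r$, so it is defined on sheaves as well as modules.

Let $U\subset\Stab_\Gamma(\D)$ be the set of normalised stability conditions for which all points are stable of phase $1$. By (S2) it is open among normalised stability conditions. In case (I), $U(Y)$ is the orbit of $U$ under the action of $\C$.

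\subsection{The heart}

Let $\theta$ be ample. The slope $\mu=\theta/r$ defines a notion of \emph{$\theta$-semistability} for pure two-dimensional modules. Let $\cT_\theta$ consist of the modules all of whose non-zero pure two-dimensional quotients have $\theta>0$. Let $\cF_\theta$ consist of the pure two-dimensional modules all of whose submodules have $\theta\le0$. These form a torsion pair, with tilt $\cH_\theta=\langle\cF_\theta[1],\cT_\theta\rangle$.

\begin{lemma}\label{heart}
If $\sigma\in U$ then $\theta$ is ample and $\cP(0,1]=\cH_\theta$. In particular $\sigma$ is determined by $Z$.
\end{lemma}

\begin{proof}
We follow \cite[Lemma 10.1]{B2}. Let $E$ be stable of phase in $(0,1]$, and not a point. By stability and Serre duality, $\Hom(E,P[k])=0$ for all points $P$ and all $k\notin[0,2]$. So $E$ is locally a complex of projective $\A$-modules in degrees $-2,-1,0$. Then $H^{-2}(E)$ is a torsion-free sheaf supported on $F_W$, hence zero. The sheaf $H^{-1}(E)$ embeds in the cokernel of an injection of Cohen-Macaulay sheaves, so is pure of dimension two or zero. If $E$ has phase $1$ then also $\Hom(E,P)=0$ for all $P$, so $H^0(E)=0$.

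It follows that $\cP(0,1]$ is the tilt at a torsion pair $(\cT,\cF)$ in which $\cF$ consists of pure two-dimensional modules. A module in $\cT$ with $\theta=0$ lies in $\cP(1)$. Its stable factors are points and shifts of two-dimensional modules, and since it has $r\ge0$ only points occur. In particular $\theta>0$ on one-dimensional modules. The same holds after a small perturbation of $\theta$, so $\theta$ is ample. We now have $\cT\subset\cT_\theta$ and $\cF\subset\cF_\theta$, which forces equality.
\end{proof}

\begin{remark}\label{spaces}
The proof that $\theta>0$ on curves also works when $Y$ is only an algebraic space, smooth and proper over $X$. One replaces $r$ by the sum of the multiplicities along the surfaces in $F$.
\end{remark}

\subsection{A Bogomolov inequality}

In this subsection $\theta$ ranges over a compact set of ample functionals. The letters $C,c,\epsilon$ denote positive constants, depending only on that set, which may change from line to line. The next lemma is a bound of Le Potier-Simpson type (compare \cite[Section 3.3]{HL}). What matters is that it is linear in $r$.

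\begin{lemma}\label{sections}
Let $G$ be a pure two-dimensional module with $\m G=0$, such that $\theta(G')\le\nu\, r(G')$ for all submodules $G'$. Then $h^0(G)\le C(1+\nu^2)\,r(G)$.
\end{lemma}

\begin{proof}
Filter the sheaf $\A/\m\A$ so that each factor either has dimension at most one, or is a line bundle $L_j$ on an integral surface. For $k\ge0$ let $G'\subset G(-k)$ be the submodule generated by global sections. It is a quotient of a sum of copies of $\A/\m\A$. Hence it is filtered by at most $r(G')$ sheaves $L_j$, together with sheaves of dimension at most one whose direct sum we call $T$. It follows that
\[0\le d(T)\le C\theta(T)\le C\big(\theta(G')+Cr(G')\big).\]
On the other hand $\theta(E(1))-\theta(E)\ge c\,r(E)$ for all modules $E$, by ampleness. So $\theta(G')\le(\nu-ck)\,r(G')$. Therefore $G'=0$ when $k>C(1+|\nu|)$. Moreover, for a general hyperplane $H$,
\[h^0(G(-k))-h^0(G(-k-1))\le h^0(G'|_H)\le C\big(r(G')+d(T)\big)\le C(1+|\nu|)\,r(G).\]
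Summing over $k$ gives the result.
\end{proof}

\begin{prop}\label{bog}
Every $\theta$-semistable module $G$ satisfies
\begin{equation}\label{bogeq}
\epsilon\|\bar G\|^2\le C\big(\theta(G)^2+r(G)^2\big)-r(G)\chi(G).
\end{equation}
\end{prop}

\begin{proof}
After division by $r(G)$ the inequality is preserved by extensions of modules of equal slope. So we can assume that $G$ is stable, of slope $\mu$. It then has no nilpotent endomorphisms, so $\m G=0$.

By duality $h^2(G)=h^0(G^D)$, where $G^D=\cE xt^1_W(G,\OO_W)$ is a pure two-dimensional module over $\A^{\mathrm{op}}$. The functional $\theta^D(E)=\theta(\mathbf R\cH om(E,\OO_W))$ agrees with $\theta$ in dimension at most one, so is ample. It satisfies $\theta^D(Q^D)=-\theta(Q)$ for pure two-dimensional $Q$. Up to zero-dimensional sheaves, the saturated submodules of $G^D$ are the duals of the pure quotients of $G$. Thus Lemma \ref{sections} applies to both $G$ and $G^D$, and gives $\chi(G)\le C(1+\mu^2)r(G)$. Enlarging $C$, we have
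\[\Delta:=C(1+\mu^2)\,r(G)-\chi(G)\ge(1+\mu^2)\,r(G).\]
We must show that $\|\bar G\|^2\le C\,r(G)\Delta$. In case (II) this is immediate, since $\bar G$ is determined by $\theta(G)$ and $r(G)$.

In case (I), fix a line bundle $B$. Tensoring by $B^n$ changes the slopes of all subsheaves and quotients of $G$ by at most $C|n|$. The same argument therefore gives
\[\chi(G\otimes B^n)\le C(1+\mu^2+n^2)\,r(G)\quad\text{for all }n\in\Z.\]
The left side equals $\chi(G)+n\lambda_B(G)+n^2\rho_B(G)$, where $\lambda_B\in\delta^\perp$ and $|\rho_B(G)|\le Cr(G)$. Hence $|n\lambda_B(G)|\le C(\Delta+n^2r(G))$. Taking $n$ close to $(\Delta/r(G))^{1/2}$ gives $\lambda_B(G)^2\le Cr(G)\Delta$.

On sheaves of dimension at most one, $\lambda_B$ is intersection with $c_1(B)$. So $\delta^\perp$ is spanned by finitely many $\lambda_B$ together with functionals vanishing on all such sheaves. The latter are combinations of multiplicities along the surfaces in $F$, so are bounded on $G$ by $Cr(G)$. This proves the claim.
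\end{proof}

\subsection{Connectedness}

Let $Z$ be normalised, with $\theta$ ample. We call $Z$ \emph{admissible} if, for some $C,\epsilon>0$, the quadratic form
\[q(v)=C\theta(v)^2+r(v)\Re Z(v)-\epsilon\|\bar v\|^2\]
is non-negative on all $\theta$-semistable modules and all modules of dimension at most one. Put $Z_a=Z+ar$. For $a\ge0$ the form $q$ is negative definite on the kernel of $Z_a$, and if $Z$ is admissible then so is $Z_a$. Proposition \ref{bog} has the following consequence.
\begin{itemize}
\item[($*$)] As $Z$ ranges over a compact set of normalised charges with $\theta$ ample, there is an $a$ such that all the $Z_a$ are admissible, with the same $C$ and $\epsilon$.
\end{itemize}

\begin{lemma}\label{exist}
If $Z$ is admissible and $\theta$ is rational, then $(Z,\cH_\theta)$ is a stability condition in $U$, and its semistable objects satisfy $q\ge0$.
\end{lemma}

\begin{proof}
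If $E\in\cH_\theta$ has $\theta(E)=0$, then $H^0(E)$ is zero-dimensional, and $H^{-1}(E)$ is zero or $\theta$-semistable of slope zero. Admissibility then shows that each $Z_a$ with $a\ge0$ is a stability function. Such an $E$ has $r(E)\le0$, with equality only if it is a zero-dimensional module. So points are simple in $\cH_\theta$.

The heart is noetherian by the usual argument \cite[Lemma 6.17]{MS}. Indeed, in a chain of quotients $E_i$ of $E$ we may assume that $\theta(E_i)$ and $H^0(E_i)$ are constant, and that the kernels have constant $H^{-1}$. The $H^{-1}(E_i)$ then form an increasing chain of pure modules with zero-dimensional cokernels. This lies in a fixed double dual, so it terminates. Since $\theta$ is discrete, Harder-Narasimhan filtrations exist for each $Z_a$ \cite[Proposition 4.10]{MS}.

We prove that $q(E)\ge0$ whenever $E\in\cH_\theta$ is $Z_a$-semistable for some $a\ge0$. This gives the support property. As in \cite[Theorem 3.5]{BMS} we use induction on $\theta(E)$.

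Suppose first that $E$ is $Z_b$-semistable for all $b\ge a$; this includes the case $\theta(E)=0$. As $b\to\infty$, phases tend to $0$ when $r>0$ and to $1$ when $r<0$. Comparing $E$ with its cohomology modules and their slope filtrations leaves three possibilities:
\begin{itemize}
\item[(a)] $E$ is a module of dimension at most one;
\item[(b)] $E$ is a $\theta$-semistable module;
\item[(c)] $G=H^{-1}(E)$ is $\theta$-semistable and $T=H^0(E)$ is zero-dimensional.
\end{itemize}
In cases (a) and (b) admissibility applies directly. In case (c), $q(E)=q(G)+r(G)\chi(T)\ge0$.

Otherwise consider the function
\[h(b)=\max_{E'\subset E}\big(\theta(E')\Re Z_b(E)-\theta(E)\Re Z_b(E')\big).\]
It is finite, non-negative and convex, and vanishes exactly when $E$ is $Z_b$-semistable. Let $b$ be its largest zero. The slopes of the linear functions in the maximum lie in a discrete set, so just to the right of $b$ the maximum is attained by a single subobject $E'\neq0,E$. Then $E'$ and $E/E'$ are $Z_b$-semistable of the same phase, and have smaller $\theta$. By induction both satisfy $q\ge0$. Since $q$ is negative definite on $\ker Z_b$, so does $E$ \cite[Appendix A]{BMS}.
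\end{proof}

\begin{thm}\label{conn}
In both models the space $U$ is non-empty and connected.
\end{thm}

\begin{proof}
By Lemma \ref{heart} we can identify $U$ with an open set of normalised charges. It is non-empty by ($*$) and Lemma \ref{exist}.

We first show that every $Z\in U$ is admissible. Choose $\eta>0$ so that $Z-\eta r-i\mu r\in U$ whenever $|\mu|\le\eta$. If $G$ is $\theta$-semistable of such a slope $\mu$, then $G[1]$ has phase $1$ for this stability condition, so $\Re Z(G)\ge\eta\,r(G)$. For slopes $|\mu|\ge\eta$ we use \eqref{bogeq}. In both cases
\[C\theta(G)^2+r(G)\Re Z(G)\ge\eta\,r(G)^2\]
for large $C$. Adding a large multiple of this inequality to \eqref{bogeq} gives admissibility. So if $Z\in U$ has rational $\theta$, the ray $(Z_a)_{a\ge0}$ lies in $U$ by Lemma \ref{exist}.

Any two points of $U$ can thus be moved, first to rational $\theta$ and then along rays. By ($*$) we reach the ends of a segment $(Z_s)_{0\le s\le1}$, on a neighbourhood of which all charges are admissible with the same constants. We claim that the segment lies in $U$.

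If not, let $s_*$ be the first time at which it leaves $U$. For $s<s_*$, a stable object remains stable at nearby charges with rational $\theta$. So it satisfies $q_s\ge0$, by Lemma \ref{exist} and continuity. The support constants are therefore bounded, and by (S1) the path has a limit $\sigma_*$.

A point $P$ is $\sigma_*$-semistable of phase $1$. Its stable factors are also stable for $s$ slightly less than $s_*$, so satisfy $q_{s_*}\ge0$. They have $\theta=0$ and $\Re Z<0$. Hence each has $r\le0$, with equality only if its class is a multiple of $\delta$. As $r(P)=0$, all the classes are multiples of $\delta$. The factors then have phase $1$ for $s<s_*$ also, where $P$ is stable. So there is only one factor, and $\sigma_*\in U$. This contradiction proves the claim.
\end{proof}

\section{The moduli space of points}\label{moduli}

This section proves Theorem \ref{geom}. Its first statement is Proposition \ref{limit}. By (S2) and the action of $\C$, it remains to treat a stability condition $\sigma$ such that $Z$ takes values in $\Q[i]$, $Z(\delta)=-1$, and every semistable object of class $\delta$ is stable. We fix such a $\sigma$. Every arc now has a unique stable limit.

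\subsection{Local structure}

By \cite[Corollary 4.3.3]{Lie} there is an algebraic space, locally of finite type, parameterising objects $E\in\D(Y)$ with proper support, $\Ext^{<0}(E,E)=0$ and $\End(E)=\C$. On the part where $\chi(E)=1$ there is a universal object $\cE$. Its fibres lie over single points of $X$, and the action of $\C[X]$ on $\cE$ defines a morphism to $X$. The skyscraper sheaves embed $X^\circ$ as an open subspace.

Let $\cM$ be the closure of $X^\circ$, with its reduced structure. The map $\cM\to X$ is an isomorphism over $X^\circ$. Lifts of an arc to $\cM$ give limits of that arc, and every stable limit arises in this way.

Let $\cK$ be the push-forward to $\cM\times\cM$ of $\mathbf R\cH om(\cE_1,\cE_2)$. This is a perfect complex with fibres $\RHom(\cE_w,\cE_{w'})$, supported on $\cM\times_X\cM$. The complement of $X^\circ$ in $\cM$ has dimension at most two, so $\cM\times_X\cM$ has codimension at least two in $\cM\times\cM$. Theorem \ref{inter}, applied at the generic points of the support of $\cK$, gives:
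\begin{itemize}
\item[($**$)] $\cK$ vanishes near any point at which its fibre is concentrated in degrees $1$ and $2$.
\end{itemize}
The next proof is a local form of the argument of \cite{BKR}.

\begin{prop}\label{smooth}
The space $\cM$ is smooth and locally separated, and has a nowhere vanishing $3$-form. Near the diagonal, $\cK$ is a line bundle on the diagonal placed in degree $3$.
\end{prop}

\begin{proof}
Let $T\to\cM$ be an \'etale chart, and let $w,w'\in T$ be closed points with the same image. By Serre duality, near $(w,w')$ the complex $\cK$ consists of free modules in degrees $0$ to $3$, with end terms of rank one. On the zero scheme of the first differential there is a morphism $\cE_1\to\cE_2$. It is invertible at $(w,w')$, hence nearby. So this zero scheme is locally $T\times_\cM T$, and $\cM$ is locally separated. By duality the same holds for the last differential.

Now take $w=w'$. Near $(w,w)$ both zero schemes are the diagonal of $T$. By ($**$), $\cK$ vanishes off the diagonal. Its restriction to $\{w\}\times T$ is thus a complex of length three, supported at $w$, whose top cohomology is the residue field. By Theorem \ref{inter}, $T$ is smooth at $w$ and the other cohomology groups vanish. This gives the description of $\cK$.

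Restricting $\cK$ to the diagonal, we get a canonical isomorphism $H^0\cong\omega_\cM\otimes H^3$ between its cohomology sheaves. The identity map trivialises $H^0$, and Serre duality trivialises $H^3$.
\end{proof}

On $X^\circ$ this $3$-form differs from a generator of $\omega_X$ by a unit, and the unit extends to $X$ by normality. So $\cM\to X$ is crepant.

\subsection{Boundedness}

Let $M_o$ be the set of closed points $w\in\cM$ over $o$ for which $\cE_w$ is stable. By Proposition \ref{open} in the appendix, $M_o$ is open in the fibre of $\cM$ over $o$, and the phase is locally constant on it. We regard it as an open subspace of that fibre.

\begin{prop}\label{bounded}
The space $M_o$ is quasi-compact.
\end{prop}

\begin{proof}
Let $\mathfrak a$ be the ideal of $X\setminus X^\circ$. Taking a log resolution gives a constant $c$ such that every divisorial valuation over $X$ satisfies $v(\mathfrak a)\le c\,A(v)$, where $A$ is the log discrepancy. For $w\in M_o$ the valuation $\ord_w$ has log discrepancy $3$, because $\cM$ is smooth and crepant. A general smooth arc through $w$ therefore meets $\mathfrak a$ to order at most $3c$.

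Let $J$ be the set of arcs meeting $\mathfrak a$ to order at most $3c$. We have shown that every point of $M_o$ is the stable limit of an arc in $J$. Lifting arcs to $Y$ identifies $J$ with a cylinder in the arc space of $Y$, that is, with the inverse image of a constructible set of finite jets.

Let $T\to\cM$ be an affine \'etale chart whose fibre over $o$ maps into $M_o$, and let $J_T\subset J$ be the set of arcs which lift to $T$. The map $T\to X$ is \'etale over $X^\circ$, so its Jacobian ideal contains a power of $\mathfrak a$. It thus has bounded order along approximate lifts of arcs in $J$. By Hensel's lemma in the form of \cite[Lemme 1]{El}, there is an $n$ such that an arc in $J$ lifts to $T$ as soon as its $n$-jet does. By Chevalley's theorem $J_T$ is a cylinder.

All objects of $\D(Y)$ occur in countably many families of finite type. So countably many charts $T$ cover $M_o$, and by Proposition \ref{limit} the corresponding $J_T$ cover $J$. Over $\C$, a countable cover of a cylinder by cylinders has a finite subcover \cite[Theorem 6.6]{Bat}, \cite[Lemma 2.4]{DL}. By uniqueness of stable limits, the corresponding finitely many charts cover $M_o$.
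\end{proof}

\subsection{Properness}

\begin{prop}\label{proper}
After replacing $X$ by an \'etale neighbourhood of $o$, there is an open subspace $M\subset\cM$ which is proper over $X$ and has fibre $M_o$.
\end{prop}

\begin{proof}
By Proposition \ref{bounded} there is a quasi-compact open $M'\subset\cM$ which contains $X^\circ$ and has fibre $M_o$. Every arc has exactly one lift to $M'$. By the flattening theorem \cite{RG} there is a projective resolution $\tilde Y\to X$, an isomorphism over $X^\circ$, such that the closure $\tilde M$ of $X^\circ$ in $M'\times_X\tilde Y$ is flat over $\tilde Y$.

The map $\tilde M\to\tilde Y$ is \'etale. Indeed, for a chart $T\to\tilde M$, local separatedness shows that $T\times_{\tilde M}T$ is locally closed in $T\times_{\tilde Y}T$. It contains the part over $X^\circ$, which is schematically dense by flatness, so it is open. Hence the diagonal of $T$ is open in $T\times_{\tilde Y}T$, and $T\to\tilde Y$ is unramified.

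Take a closed point of $\tilde Y$ over $o$, and an arc passing through it. The lifts of the arc to $M'$ correspond to the preimages of the point in $\tilde M$. So there is exactly one preimage, and $\tilde M\to\tilde Y$ is an isomorphism over the fibre at $o$. By proper base change for \'etale sheaves, after shrinking $X$ there is a section $s\colon\tilde Y\to\tilde M$. It is an open immersion.

The map $\tilde M\to M'$ is proper and surjective. So the image of $\tilde M\setminus s(\tilde Y)$ is closed, and it misses $M_o$. Let $M$ be its complement. The inverse image of $M$ in $\tilde Y$ is open and contains the fibre at $o$, so is all of $\tilde Y$ after a further shrinking. Then $\tilde Y\to M$ is proper and surjective, and it follows that $M$ is separated and proper over $X$.
\end{proof}

\subsection{Proof of Theorem \ref{geom}}

Since $X$ is normal, $M_o$ is connected. So the objects $\cE_w$ for $w\in M_o$ all have the same phase. If $w\neq w'$, stability and Serre duality show that $\RHom(\cE_w,\cE_{w'})$ is concentrated in degrees $1$ and $2$. By ($**$), Proposition \ref{smooth} and properness, after shrinking $X$ the complex $\cK$ on $M\times M$ is a line bundle on the diagonal in degree $3$.

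Let $\Phi\colon\D(M)\to\D(Y)$ be the functor with kernel $\cE$. The composite of $\Phi$ with its right adjoint has kernel $\cK[3]$, up to a line bundle. The unit of the adjunction is a map of line bundles on the diagonal which is non-zero at each point. So $\Phi$ is fully faithful. Both canonical bundles are trivial, so the left and right adjoints agree. As $\D(Y)$ is indecomposable, $\Phi$ is an equivalence, as in \cite{BKR}. By construction $\Phi^{-1}(\sigma)\in U(M)$.

It remains to prove that $M$ is projective over $X$. The functional $\theta=\Im Z$ is rational and kills $\delta$. So a positive multiple of it equals $\chi(V,-)$ for a class $V$ of rank zero on $M$. Put $L=(\det V)^{-1}$; this is the divisor class considered in \cite{BCZ}. By Remark \ref{spaces}, $L$ has positive degree on every curve in $M_o$. Since $U(M)$ is open, the same is true of $L\pm\epsilon B$ for any divisor $B$ and small $\epsilon$.

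Let $\Sigma\subset M_o$ be an irreducible surface, and choose a prime divisor $B$ meeting it in a curve. Then $L\cdot B\cdot\Sigma>0$. Also $(L-\epsilon B)^2\cdot\Sigma\ge0$ for small $\epsilon>0$, because $L-\epsilon B$ is nef. This forces $L^2\cdot\Sigma>0$. By the Nakai-Moishezon criterion for algebraic spaces \cite[Theorem 3.11]{Ko2}, $L$ is ample on $M_o$. Hence it is relatively ample near $o$, and we can take $Y'=M$.

The last statement of the theorem follows because the hypersurfaces in (S2) are locally finite. \qed

\section{Flops}\label{flops}

To compare the chambers of two resolutions related by a flop, we use a stability condition on the wall between them. Throughout this section we work in model (II) of Section \ref{models}. Fix $\sigma\in U$, which exists by Theorem \ref{conn}.

\subsection{The support property}

So far $\sigma$ has the support property only for the small lattice $\Gamma$. We improve this by bounding Hom spaces in terms of mass after restricting to a hyperplane section. For this idea on projective schemes see \cite{LLL,Ch}.

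\begin{prop}\label{full}
The stability condition $\sigma$ has the support property for $N$.
\end{prop}

\begin{proof}
We must show that $|\chi(V_1,E)|\le C\,m(E)$ for each vector bundle $V_1$ on $Y$, with $C$ independent of $E$. This is already known when $V_1=V(-n)$, since then it is a value of the Hilbert polynomial.

The map $g$ is an isomorphism at the generic point of each surface in $F$. For $n\gg0$ we can thus choose an injection $V(-n)^{\oplus\rk V_1}\to V_1^{\oplus\rk V}$ which is an isomorphism at those points. Let $T$ be its cokernel. It is enough to bound the total dimension of $\RHom(T,E)$.

Choose $s\in H^0(W,\OO(k))$ which kills $T$ and does not vanish on any surface in $F_W$. Let $E_s$ be the cone on $s\colon E(-k)\to E$. Then $\RHom(T,E)$ is a direct summand of $\RHom(T,E_s)$. Tensoring by $\OO(k)$ preserves $U$, which is connected by Theorem \ref{conn}. So (S3) gives
\[m(E_s)\le m(E)+m(E(-k))\le C\,m(E).\]
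The cohomology modules of $E_s$ have dimension at most one and are killed by $s^2$. They lie in $\cH_\theta$, so $m(E_s)$ is the sum of their masses. Thus we can assume that $E$ is such a module.

Consider the Harder-Narasimhan polygon of $E$ formed using submodules only. It is convex, and is contained in the polygon formed using all subobjects in $\cH_\theta$. So its length is at most $m(E)$. It therefore suffices to prove
\[\dim\RHom(T,G)\le C\big(d(G)+|\chi(G)|\big)\]
when $G$ is a point, or a pure one-dimensional module which is killed by $s^2$ and stable for the slope $\chi/d$. Such a $G$ is also killed by $\m$. So it is a module over $\A|_\Lambda$, where $\Lambda=F_W\cap\{s^2=0\}$ has dimension at most one.

Resolve $T$, as a complex of $\A$-modules, by sums of the $\A(-n)$. The groups $\Hom(T,G[i])$ vanish outside a fixed range, so only finitely many terms matter. We are reduced to bounding $h^0(G)$ and $h^1(G)$, for $G$ and a fixed finite set of its twists. This is clear for points.

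Otherwise let $G'\subset G$ be the submodule generated by global sections. Stability gives $\chi(G')\le|\chi(G)|$. Up to a zero-dimensional module, $G'$ is generated by at most $d(G)$ sections. So $h^1(G')\le d(G)\,h^1(\A|_\Lambda)$. This bounds $h^0(G)=\chi(G')+h^1(G')$, and hence also $h^1(G)$.
\end{proof}

\subsection{Crossing the wall}

Let $\Psi\colon\D(Y^+)\to\D(Y)$ be the equivalence of Section \ref{models}. The following extends a result of Toda \cite{To} to resolutions with compact divisors.

\begin{prop}\label{wall}
The stability condition $\sigma\in\Stab(\D)$ lies in the closures of both $U(Y)$ and $\Psi(U(Y^+))$.
\end{prop}

\begin{proof}
For $y\in F$, the sheaf $\OO_y$ corresponds to a zero-dimensional $\A$-module. So it lies in $\cP(1)$, and its subobjects there are its perverse subsheaves. Let
\[0\longrightarrow P\longrightarrow\OO_y\longrightarrow Q\longrightarrow0\]
be an exact sequence of non-zero perverse sheaves. The long exact cohomology sequence shows that $P$ is a sheaf surjecting onto $\OO_y$. Thus $Q=G[1]$, with $G$ a sheaf supported on a fibre of $g$. Since zero-dimensional sheaves are perverse, $G$ is one-dimensional.

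Let $B$ be relatively ample on $Y$, and put $d_B(E)=\chi(E\otimes B)-\chi(E)$. Then $d_B(P)=d_B(G)>0$. By Proposition \ref{full} we can deform $\sigma$ to the central charge $Z+i\epsilon d_B$, for small $\epsilon>0$. Now $\OO_y$ still has phase $1$, and every such $P$ has smaller phase. By (S2) the deformed stability condition lies in $U(Y)$. The same argument applies to $Y^+$.
\end{proof}

\subsection{Proofs of the remaining results}

\begin{proof}[Proof of Theorem \ref{main}]
The first statement is Theorem \ref{conn} together with (S2). Any projective crepant resolution $Y'$ is connected to $Y$ by a sequence of flops over $X$, through projective crepant resolutions \cite{Ko1,Ka}. Apply Proposition \ref{wall} to each flop, and Theorem \ref{conn} to each resolution. This gives an equivalence $\Psi\colon\D(Y')\to\D(Y)$ over $X$ with $\Psi(U(Y'))\subset\Stab^\dagger(\D)$.

Now let $\Sigma$ be any component of $\Stab(\D)$. By Theorem \ref{geom} it meets $\Phi(U(Y'))$ for some $Y'$ and $\Phi$. Taking $\Psi$ as above, the autoequivalence $\Phi\circ\Psi^{-1}$ takes $\Stab^\dagger(\D)$ to $\Sigma$.
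\end{proof}

\begin{proof}[Proof of Corollary \ref{helix}]
By \cite[Theorem 6.3.1]{V2} and the flop equivalences, there is an equivalence $\D(B)\to\D(Y)$ which is linear over $X$. The finite-dimensional modules supported at $o$ give a heart in $\D$ of finite length, with finitely many simple objects. Once $X$ is small enough for the idempotents of $B$ at $o$ to lift, their classes form a basis of $N$. Sending them to the upper half-plane defines a point of $\Stab(\D)$. By Theorem \ref{main} an autoequivalence moves this point into any given component.
\end{proof}

\appendix

\section{Openness of semistability}

We need a version of the open heart property of Abramovich and Polishchuk \cite{AP}. Their setting is the derived category of a projective variety, so we give the argument for $\D$.

\begin{lemma}\label{amp}
If $\cH$ is the heart of a bounded t-structure on $\D$, there is an $n$ such that all objects of $\cH$ have their cohomology sheaves in degrees $[-n,n]$.
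\end{lemma}

\begin{proof}
Embed $Y$ in $X\times\PP^l$, and let $A$ be the pull-back to $Y$ of the Koszul complex on a set of generators of $\m$. The objects $A(-i)$ for $0\le i\le l$ lie in $\D$. By boundedness and Serre duality, $\RHom(A(-i),E)$ lies in a fixed range of degrees for $E\in\cH$. By Nakayama's lemma the same is true of $\mathbf R\Gamma(E(i))$. Beilinson's resolution then bounds the push-forward of $E$ along the affine map $Y\to\PP^l$.
\end{proof}

\begin{prop}\label{open}
Suppose that $Z$ takes values in $\Q[i]$ and $Z(\delta)=-1$. Let $T$ be a scheme of finite type, and $\cE$ a perfect complex on $Y\times T$, supported on $F\times T$, whose fibres have class $\delta$. Then the set of closed points $t$ with $\cE_t\in\cP(1)$ is open.
\end{prop}

\begin{proof}
Passing to a resolution, we can assume that $T=\Spec A$ is smooth. We first show that if a bounded t-structure on $\D$ has noetherian heart $\cH$, then the condition $\cE_t\in\D^{\le0}$ is open.

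The t-structure extends to quasi-coherent complexes supported on $F$, with heart $\operatorname{Ind}\cH$. The objects $E\otimes A$ for $E\in\cH$ generate a t-structure on quasi-coherent complexes supported on $F\times T$. For this t-structure, push-forward to $Y$ is exact and conservative, and the heart consists of the $A$-modules in $\operatorname{Ind}\cH$ (see \cite[Section 2.1]{Po}, \cite[Section 5]{BL}). Restriction to an affine open subset of $T$ is exact, and restriction to a closed point is right exact.

By the Hilbert basis theorem the objects $E\otimes A$ are noetherian. They generate a thick subcategory containing $\cE$. So $\cE$ has finitely many non-zero cohomology objects $H^j$, and they are noetherian. Each $H^j$ thus has a left resolution by objects $E\otimes A$. By Lemma \ref{amp} it is a bounded complex with coherent cohomology sheaves.

Suppose $\cE_t\in\D^{\le0}$. We show by induction on $\dim T$ that $H^j=0$ for $j>0$ after shrinking $T$ around $t$. Let $s\in A$ define a smooth divisor $T_1$ through $t$. By induction we can assume that $\cE|_{T_1}$ lies in degrees $\le0$. Then $s$ is surjective on $H^j$ for $j>0$, hence bijective because $H^j$ is noetherian. So the support of the coherent complex $H^j$ misses $F\times T_1$. Since $F$ is proper, $H^j$ vanishes over a neighbourhood of $t$. Right exactness now gives $\cE_{t'}\in\D^{\le0}$ for all $t'$ near $t$.

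Finally suppose $\cE_t\in\cP(1)$. Take a small $\epsilon>0$ with $\cot(\pi\epsilon)$ rational. By (S4) the heart $\cP(1-\epsilon,2-\epsilon]$ is noetherian, so nearby fibres have all their phases greater than $1-\epsilon$. Applying the same argument to the derived dual of $\cE$, and the dual stability condition, shows that their phases are less than $1+\epsilon$. Their Harder-Narasimhan factors then have bounded mass, and so finitely many classes. For $\epsilon$ small enough all these factors have phase $1$.
\end{proof}

\end{document}
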